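\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Shock reflection by a cone]{Global regular reflection of a plane shock by a circular cone in a Chaplygin gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a plane shock that meets a solid circular cone head on, for a Chaplygin gas in any space dimension $n\ge3$. Let $\theta$ be the half-angle of the cone and let $\rho_0<\rho_1$ be the densities on the two sides of the shock. We prove that a global self-similar regular reflection exists if and only if $(\rho_1/\rho_0-1)\sin\theta<1$. No smallness is assumed. In contrast with reflection by a wedge, the supersonic flow behind the reflected shock is not uniform, and the sonic surface is unknown. We construct this flow up to the sonic surface, and show that the surface is $C^2$ with mean curvature equal to the density. The subsonic flow is then obtained from envelopes of exact solutions and the continuity method. It joins the supersonic flow continuously.
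\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec1}

A plane shock that reaches the vertex of a cone is reflected, and the resulting flow is self-similar. This is the simplest shock reflection that is truly three-dimensional. Whitham \cite{Wh} treated it by an approximate theory in 1959, and it has been studied in shock tubes since the work of Bryson and Gross \cite{BG,YST}. In this paper we determine, for a Chaplygin gas, exactly when the reflection is regular, and we construct the whole flow field in that case.

The rigorous theory has been developed for wedges. Chen and Feldman \cite{CF10,CF18} constructed global regular reflections for polytropic potential flow. For the Chaplygin gas this was done by Serre \cite{S09}; see \cite{CQ,Lo} for related boundary value problems. In those works the supersonic flow behind the reflected shock is a constant state, so that the sonic line is a known circular arc. For the Chaplygin gas, three-dimensional results are available for steady flows, among them the interaction of three shocks \cite{S11} and the flow past a $\Lambda$-shaped wing \cite{HLY}. There too the flow outside the degenerate boundary is piecewise constant. We know of no published global existence theorem for the reflection by a cone.

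The difficulty is that no moving constant state satisfies the slip condition on a cone. One must solve a nonlinear hyperbolic problem with large data all the way to its unknown degenerate boundary. One must then show that this boundary is good enough to carry an elliptic solution. Even in two dimensions, sonic curves of non-uniform flows are delicate; see \cite{CFGX,WS}.

Our treatment of the elliptic region rests on the idea of Han, Long and Yuan \cite{HLY}, which extends a method of Serre \cite{S09} to solid walls. One lifts the degenerate boundary value by a parameter $\varepsilon$. One traps the solution between envelopes of exact solutions whose normal derivatives have a sign on the wall, and deduces a Lipschitz bound that closes a continuity argument. We show that a positive lower bound for the mean curvature of the sonic surface is what makes such envelopes work for the cone. This bound comes from the hyperbolic region, where we use inclination angles and characteristic decompositions in the manner of \cite{LYZ}. The new points there are a sign structure that persists for all admissible data (Lemma \ref{lem:global}) and an argument that excludes concentration at the sonic surface (Lemmas \ref{lem:decay} and \ref{lem:bound}). To match the two regions we use the relation, noted in \cite{S11}, with minimal graphs in hyperbolic space, and we adapt the boundary analysis of Hardt and Lin \cite{HL,Lin}.

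We now state the problem. After a choice of units the pressure is $p=-1/\rho$, up to a constant, and the sound speed is $c=1/\rho$. Shocks in this gas are characteristic and create no vorticity \cite{S09}. We therefore use the equations of potential flow,
\begin{equation}\label{pot}
\rho_t+\dv(\rho\nabla\Phi)=0,\qquad \Phi_t+\tfrac12|\nabla\Phi|^2=\tfrac12c^2 .
\end{equation}
Write $x=(x_1,x')\in\R^n$ and fix $\theta\in(0,\pi/2)$. The gas fills the exterior $\Lambda$ of the cone $\{|x'|\le x_1\tan\theta\}$, whose vertex is $O$. At $t=0$ it is at rest with density $\rho_0$ in $\{x_1>0\}$. In $\{x_1<0\}$ it has density $\rho_1>\rho_0$ and velocity $Ue_1$, where $U=c_0-c_1$ and $c_i=1/\rho_i$. These are states (0) and (1). They are joined by the incident shock $x_1=c_0t$.

Put $\xi=x/t$ and $\Phi=t(\varphi(\xi)+|\xi|^2/2)$. The velocity is $v=D\varphi+\xi$, and \eqref{pot} becomes
\begin{equation}\label{ss}
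\dv(\rho D\varphi)+n\rho=0,\qquad c^2=\rho^{-2}=|D\varphi|^2+2\varphi .
\end{equation}
This equation is elliptic (subsonic) where $\varphi>0$ and hyperbolic (supersonic) where $\varphi<0$. The two given states are
\[
\varphi_0=\tfrac12(c_0^2-|\xi|^2),\qquad \varphi_1=\tfrac12(c_1^2-|\xi-Ue_1|^2).
\]

\begin{center}
\fbox{\parbox{0.9\linewidth}{\textbf{Problem A.} Find a locally Lipschitz function $\varphi$ on $\overline\Lambda$, with $\rho>0$ a.e. and $\rho\in L^1_{loc}(\overline\Lambda)$, such that
\[
\int_\Lambda(\rho D\varphi\cdot D\zeta-n\rho\zeta)\,d\xi=0\quad\text{for all }\zeta\in C_c^\infty(\R^n),
\]
and such that, outside a bounded set, $\varphi=\varphi_0$ for $\xi_1>c_0$ and $\varphi=\varphi_1$ for $\xi_1<c_0$.}}
\end{center}

The integral identity contains the slip condition. Write $z=\xi_1$ and $r=|\xi'|$. In the $(z,r)$ half-plane the incident shock meets the wall at $P_0=(c_0,c_0\tan\theta)$. An axisymmetric solution is a \emph{regular reflection} if near $P_0$ it consists of state (0), state (1), and a third flow. The third flow lies between the wall and a $C^2$ curve that leaves $P_0$ transversally to the wall into $\{z<c_0\}$. It is $C^2$ with $c>0$ up to its boundary.

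\begin{theorem}\label{main}
Let $n\ge3$, $\theta\in(0,\pi/2)$ and $\rho_1>\rho_0>0$. Problem A has a regular reflection solution if and only if
\begin{equation}\label{cond}
\Big(\frac{\rho_1}{\rho_0}-1\Big)\sin\theta<1 .
\end{equation}
When \eqref{cond} holds, there is such a solution with the following properties.
\begin{enumerate}
\item[(i)] The reflected shock is generated by a segment $P_0P_1$. For a constant $\rho_*>\rho_1$, the density just behind it is
\begin{equation}\label{jump}
\rho=\rho_1+(\rho_*-\rho_1)\big(|\xi-P_1|/r\big)^{(n-2)/2}.
\end{equation}
\item[(ii)] The subsonic region is bounded by the cone and by a $C^2$ sonic surface $\Gamma$. The meridian of $\Gamma$ is strictly convex, and the mean curvature of $\Gamma$ equals $\rho$.
\item[(iii)] Away from the two shocks and $O$, the density and the velocity are continuous. They are smooth there, except on $\Gamma$ and, if $U>c_1$, on the Mach cone of state (1) at $O$.
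\item[(iv)] The functions $v$ and $1/\rho$ are bounded. The density is bounded if $U\ne c_1$. If $U=c_1$, it is bounded outside every neighbourhood of $O$.
\item[(v)] Momentum and energy are conserved in $\Lambda$ in the sense of distributions. Thus $(\rho,v)$ is an admissible weak solution of the isentropic Euler equations.
\end{enumerate}
\end{theorem}

\begin{remark}
Condition \eqref{cond} is the same as $U\sin\theta<c_1$. It holds for every cone if $\rho_1\le2\rho_0$, and it holds for any given shock if the cone is slender enough.
\end{remark}

\begin{remark}
The necessity of \eqref{cond} is an elementary computation at $P_0$. The content of the theorem is that there is no further obstruction, although the conical geometry generates new waves behind the reflected shock.
\end{remark}

Section \ref{sec2} constructs the supersonic flow and the sonic surface, and reduces Problem A to a degenerate elliptic problem, Problem B. Section \ref{sec3} solves Problem B and proves Theorem \ref{main}. Section \ref{sec4} compares the cone with the wedge and lists what we have not proved. Appendix \ref{app} derives the characteristic identities.

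\section{Analysis of the flow outside the sonic surface and the shock structures}\label{sec2}

Time no longer appears, so the letter $t$ is free. We identify axisymmetric sets and functions with their sections in the $(z,r)$ half-plane, and put
\[
m=n-2,\qquad \lambda=\frac n2=1+\frac m2,\qquad q=D\varphi,\qquad \Psi=\varphi+\frac{|\xi|^2}2 .
\]
Constants $C$ depend only on $n,\theta,\rho_0,\rho_1$ unless stated otherwise. For smooth axisymmetric flows \eqref{ss} reads
\begin{equation}\label{nd}
a^{ij}\Psi_{ij}+\frac{m v_r}{r}=0,\qquad a^{ij}=\delta_{ij}-\frac{q_iq_j}{c^2}.
\end{equation}
Here the indices run over $(z,r)$, and $v_r$ is the radial component of $v$.

\subsection{The reflected shock}
We measure directions from the wall by setting
\[
\tau(a)=(-\cos(a-\theta),\sin(a-\theta)),\qquad X=\xi\cdot\tau(0),\qquad Y=\xi\cdot\tau(\pi/2).
\]
Then $\tau'(a)=\tau(a+\pi/2)$, the wall lies on $\{Y=0\}$, and $\tau(0)$ points from $P_0$ to $O$.

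Let $\mathcal C_1$ be the circle $\{\varphi_1=0\}$, with centre $O_1=(U,0)$ and radius $c_1$. The line $z=c_0$ touches $\mathcal C_1$ at distance $u_0=c_0\tan\theta$ from $P_0$. Hence the other tangent from $P_0$ touches $\mathcal C_1$ at
\[
P_1=P_0+u_0\tau(\gamma),\qquad \gamma=\theta-\frac\pi2+2\mu_1,\qquad \mu_1=\arctan\frac{c_1}{u_0}.
\]

\begin{lemma}\label{lem:local}
We have $\gamma<\mu_1<\pi/2-\theta$, and $\gamma>0$ is equivalent to \eqref{cond}. If a regular reflection exists, then \eqref{cond} holds.
\end{lemma}

\begin{proof}
The first claim follows from $\tan\mu_1=(c_1/c_0)\cot\theta<\cot\theta$. Seen from $P_0$, the direction of $O_1$ makes the angle $\mu_1$ with the tangents and the angle $\pi/2-\theta-\mu_1$ with the wall. So $\gamma>0$ means that $c_1$ exceeds the distance $U\sin\theta$ from $O_1$ to the wall. This is \eqref{cond}.

Consider a regular reflection, and let $\nu$ be a unit normal of the reflected curve. The quantity $\varkappa=c^2-(q\cdot\nu)^2$ depends only on $\varphi$ and its tangential derivative, so it does not jump. Neither does the mass flux $q\cdot\nu/\sqrt{(q\cdot\nu)^2+\varkappa}$. If $\varkappa\neq0$, this flux determines $q\cdot\nu$. But $q$ must jump at $P_0$, because state (1) violates the slip condition. Hence $\varkappa=0$ at $P_0$, which says that the tangent line of the curve touches $\mathcal C_1$. The direction of the curve is $\tau(a)$ with $0<a<\theta+\pi/2$. Since $\gamma+\pi>\theta+\pi/2$, we get $a=\gamma$.
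\end{proof}

From now on we assume \eqref{cond}. The reflected shock will be the segment $S=P_0P_1$.

\subsection{The flow behind the reflected shock}
Where $\varphi<0$, define $u>0$, $\mu\in(0,\pi/2)$ and $\sigma$ by
\begin{equation}\label{defs}
\varphi=-\frac{u^2}{2},\qquad c=u\tan\mu,\qquad q=\frac{u}{\cos\mu}\,\tau(\sigma).
\end{equation}
The characteristic directions are $\tau(\alpha)$ and $\tau(-\beta)$, where $\alpha=\mu+\sigma$ and $\beta=\mu-\sigma$. Let $\partial_+=\tau(\alpha)\cdot D$ and $\partial_-=\tau(-\beta)\cdot D$, so that $\partial_\pm u=-1$. Put
\[
R=\frac ru,\qquad N=\rho v_r,\qquad \kappa=1+\frac{mv_r}{2r}.
\]
By \eqref{defs},
\begin{equation}\label{alg}
R\cos\mu=N\sin\mu+\sin(\theta-\sigma),\qquad
\kappa=1+\frac{mN}{2R}\tan\mu=\lambda-\frac{m\sin(\theta-\sigma)}{2R\cos\mu}.
\end{equation}
By Appendix \ref{app}, equation \eqref{nd} is equivalent to either of
\begin{equation}\label{angles}
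u\,\partial_-\alpha=\kappa\sin2\mu,\qquad u\,\partial_+\beta=\kappa\sin2\mu .
\end{equation}

We use characteristic coordinates on $\Delta=\{0\le s\le t<u_0\}$, in which the shock is $s=0$ and the wall is $s=t$. Write $\partial_t=f\partial_+$ and $\partial_s=g\partial_-$. We solve
\begin{equation}\label{sys}
\begin{gathered}
\alpha_s=\frac gu\kappa\sin2\mu,\qquad \beta_t=\frac fu\kappa\sin2\mu,\qquad f_s=g_t=-\frac{2fg}{u}\kappa\cos^2\mu,\\
(\xi,u)_s=g\,(\tau(-\beta),-1),\qquad (\xi,u)_t=f\,(\tau(\alpha),-1),
\end{gathered}
\end{equation}
with the data
\begin{equation}\label{data}
\begin{aligned}
&\alpha=\gamma,\quad f=1,\quad (\xi,u)=(P_0+t\tau(\gamma),\,u_0-t)&&\text{on }s=0,\\
&\beta=\alpha,\quad g=f&&\text{on }s=t .
\end{aligned}
\end{equation}
Here $\mu=(\alpha+\beta)/2$ and $\sigma=(\alpha-\beta)/2$, while $N$ and $\kappa$ are defined by \eqref{alg}. Since $\kappa\cos\mu$ is a smooth function of the unknowns on $\{u>0,\ r>0\}$, so are the right-hand sides of \eqref{sys}.

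The estimates rest on the quantities
\begin{gather*}
A=-\partial_+\alpha,\qquad B=-\partial_-\beta,\qquad Z=\frac{mN}{r},\\
p_+=R+\sin(\alpha-\theta),\qquad p_-=R-\sin(\beta+\theta).
\end{gather*}
Appendix \ref{app} shows that $u\partial_\pm R=p_\pm$ and that
\begin{gather}
\partial_+(R^{m/2}N)=\frac{R^{m/2}p_-}{2\sin^2\mu}A,\qquad
\partial_-(R^{m/2}N)=\frac{R^{m/2}p_+}{2\sin^2\mu}B,\label{eqN}\\
\begin{aligned}
u\partial_-A&=\Big(4\kappa\cos^2\mu-1-\frac{mp_-}{2R}\Big)A+\lambda\frac{p_+}{R}Z\sin^2\mu,\\
u\partial_+B&=\Big(4\kappa\cos^2\mu-1-\frac{mp_+}{2R}\Big)B+\lambda\frac{p_-}{R}Z\sin^2\mu .
\end{aligned}\label{eqA}
\end{gather}

\begin{lemma}\label{lem:global}
Problem \eqref{sys}--\eqref{data} has a smooth solution on a region $\cT\subset\Delta$, bounded by $s=0$, by $s=t$, and by a decreasing Lipschitz curve on which $u=0$. This curve joins $(0,u_0)$ to a point $(t_*,t_*)$. There are constants $f_0,r_0>0$ such that in $\cT$
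\begin{gather*}
\gamma\le\alpha\le\beta<\pi-\gamma,\qquad \gamma\le\mu<\pi/2,\qquad 1\le\kappa\le\lambda,\\
f_0\le f,g\le1,\qquad \max\{u,r_0\}\le r\le 3u_0,\qquad A,B\ge0 .
\end{gather*}
Moreover, $R^{m/2}N$ is positive, nondecreasing in $s$ and in $t$, and constant on $s=0$.
\end{lemma}

\begin{proof}
The unknowns $(\alpha,f,\xi,u)$ are transported in $s$ from $s=0$, and $(\beta,g)$ are transported in $t$ from $s=t$. The equation for $(\xi,u)_t$ holds on $s=0$. It is preserved because the first line of \eqref{sys} gives $f_s=g_t$ and $(f\tau(\alpha))_s=(g\tau(-\beta))_t$. On $s=t$ we have $Y_s+Y_t=0$, hence $Y=0$.

The system is semilinear and diagonal. Picard iteration gives a smooth solution near the origin, which can be continued as long as it stays in a compact subset of $\{u>0,\ r>0\}$. At the origin, $R=1$, $\mu=\gamma$, and
\[
N=N_0:=\frac{\cos\gamma-\sin\theta}{\sin\gamma}>0
\]
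by Lemma \ref{lem:local}. Consider a region that contains, with each point, all points of $\Delta$ with smaller coordinates. Suppose that on it the solution exists, $0<\mu<\pi/2$ and $N>0$. We derive bounds which keep these inequalities strict on $\{u\ge h\}$ for every $h>0$.

1. The equations for $f$ and $g$ give $f,g>0$. By \eqref{alg}, $\kappa>1$. Hence $\alpha_s,\beta_t>0$ and $f_s,g_t<0$. With \eqref{data} this gives $\alpha,\beta\ge\gamma$ and $f,g\le1$. In particular $u\ge u_0-2t$ and $r\le3u_0$.

2. Since $\partial_\pm(r-u)\ge0$, we have
\[
r-u\ge(r-u)(0,t)=t\,(1+\sin(\gamma-\theta))\ge t\,(1-\sin\theta).
\]
Thus $R\ge1$ and $p_\pm\ge0$. Together with $u\ge u_0-2t$, this also gives $r\ge r_0$.

3. We have $A=0$ on $s=0$. On $s=t$ we have $\alpha_s=\beta_t$, so differentiating $\alpha=\beta$ gives $A=B$. The terms containing $Z$ in \eqref{eqA} are nonnegative. Hence $A\ge0$, and then $B\ge0$. By \eqref{eqN}, $R^{m/2}N$ is nondecreasing in both variables. It equals $N_0$ on $s=0$, and so $N\ge N_0R^{-m/2}$.

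4. From $\alpha_t\le0\le\beta_t$ and \eqref{data} we get $\alpha\le\beta$. From $\beta_s\le0$ we get $\beta(s,t)\le\beta(0,t)<\pi-\gamma$. So $\gamma-\pi/2<\sigma\le0$, and \eqref{alg} yields
\begin{equation}\label{novac}
R\cos\mu\ge\sin(\theta-\sigma)\ge\min\{\sin\theta,\cos\theta\},\qquad \kappa\le\lambda .
\end{equation}

5. Finally $(\log f)_s=-\alpha_s\cot\mu$ and $(\log g)_t=-\beta_t\cot\mu$. Since $\mu\ge\gamma$ and $\gamma\le\alpha,\beta<\pi$, we obtain $f,g\ge f_0:=e^{-\pi\cot\gamma}$.

The solution therefore continues until $u=0$. The shape of $\cT$ follows from $-1\le u_s,u_t\le-f_0$.
\end{proof}

It remains to bound $\rho=\cot\mu/u$ from above as $u\to0$. The first step excludes a corner of the sonic curve.

\begin{lemma}\label{lem:decay}
We have $\cos\mu\to0$ uniformly in $\cT$ as $u\to0$.
\end{lemma}

\begin{proof}
Put $\eta=N/R$. By \eqref{alg},
\begin{equation}\label{eta}
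\eta\sin\mu\le\cos\mu\le\eta+u/r_0 ,
\end{equation}
so it suffices to prove $\eta\to0$. Suppose both coordinates of $P'\in\cT$ are at least those of $P$. Then $r(P')\le r(P)+u(P)\le2r(P)$. Since $R^\lambda\eta$ is nondecreasing,
\begin{equation}\label{harnack}
\eta(P')\ge\Big(\frac{u(P')}{2u(P)}\Big)^{\lambda}\eta(P).
\end{equation}

Write the curve $u=0$ as $s=\hat s(t)$, or as $t=\hat t(s)$. For $t_*<t<u_0$ let
\[
\bar\beta(t)=\lim_{s\uparrow\hat s(t)}\beta(s,t)=\inf_s\beta(s,t).
\]
This function is bounded. It is nondecreasing because $\beta_s\le0\le\beta_t$.

To $P=(s,t)\in\cT$ we attach the interval $I(P)=(\max\{t,t_*\},\hat t(s))$. Its length lies between $f_0u(P)/2$ and $u(P)/f_0$. This is clear if $t\ge t_*$. If $t<t_*$, the lower bound follows from $u(P)\le2(t_*-s)$ and $\hat t(s)-t_*\ge f_0(t_*-s)$.

Let $t_1<t_2$ lie in $I(P)$, and consider the segment $\{\hat s(t_2)\}\times[t_1,(t_1+t_2)/2]$. Its points satisfy \eqref{harnack}, and on it $f_0(t_2-t_1)/2\le u\le t_2-t_1$. By \eqref{sys} and \eqref{eta}, $\beta_t\ge2f_0\eta\sin^2\gamma/u$. The integral of $\beta_t$ over the segment is at most $\bar\beta(t_2)-\bar\beta(t_1)$. Therefore
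\begin{equation}\label{incr}
\bar\beta(t_2)-\bar\beta(t_1)\ge\frac1C\Big(\frac{t_2-t_1}{u(P)}\Big)^\lambda\eta(P).
\end{equation}

Now let $u(P^i)\to0$. Along a subsequence, the intervals $I(P^i)$ shrink to a point $t_0$. The closure of the first or of the last third of $I(P^i)$ misses $t_0$. The increment of $\bar\beta$ over that third tends to zero, because a bounded monotone function has one-sided limits. By \eqref{incr}, $\eta(P^i)\to0$.
\end{proof}

\begin{lemma}\label{lem:bound}
The functions $\alpha,\beta,A,B,Z$ extend continuously to $\overline{\cT}$. On the curve $u=0$ we have $\mu=\pi/2$ and $A=B=Z$.
\end{lemma}

\begin{proof}
We have $p_\pm/R=1+O(u)$ and $\sin\mu\ge\sin\gamma$. So \eqref{eqN} and \eqref{eqA} take the form
\begin{equation}\label{model}
\begin{aligned}
u\partial_-A&=\lambda(Z-A)+\cE_1, & u\partial_+B&=\lambda(Z-B)+\cE_2,\\
u\partial_+Z&=\tfrac m2(A-Z)+\cE_3, & u\partial_-Z&=\tfrac m2(B-Z)+\cE_4,
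\end{aligned}
\end{equation}
where $|\cE_i|\le C(u+\cos^2\mu)M$ and $M=\max\{A,B,Z\}$. On $s=0$ we have $A=0$ and $0<Z\le Cu^{m/2}$.

Let $\omega$ be a positive continuous function with $|\cE_i|\le\omega(u)M$. We claim that
\[
M<\Theta(u):=C_1\exp\Big(2\int_u^{u_0}\frac{\omega(h)}{h}\,dh\Big)
\]
whenever $C_1>\sup_{s=0}Z$. If not, take a point with the largest value of $u$ at which $M=\Theta$. Suppose $A=\Theta$ there. Then $s>0$, and $u\partial_-A\ge u\partial_-\Theta=2\omega\Theta$. But \eqref{model} gives $u\partial_-A\le\omega\Theta$, a contradiction. The same argument applies if $Z=\Theta$. If only $B=\Theta$, then $s<t$ because $A=B$ on the wall, and we argue with $\partial_+$. The claim is proved.

By Lemma \ref{lem:decay} we may choose $\omega$ with $\omega(0+)=0$. This gives $M\le Cu^{-1/2}$, and then $\cos\mu\le Cu^{1/2}$ by \eqref{eta}. We may now choose $\omega(h)=Ch$, and conclude that $M\le C$. Hence $\cos\mu\le Cu$ and $|\cE_i|\le Cu$. By \eqref{angles}, $\alpha$ and $\beta$ are Lipschitz.

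Next put $W_1=A-Z$ and $W_2=B-Z$. Then
\[
u\partial_-W_1=-\lambda W_1-\tfrac m2W_2+O(u),\qquad
u\partial_+W_2=-\lambda W_2-\tfrac m2W_1+O(u).
\]
Also $|W_1|\le Cu^{1/2}$ on $s=0$, and $W_1=W_2$ on $s=t$. We have $\lambda-m/2=1$, whereas $u\partial_\pm u^{1/2}=-u^{1/2}/2$. So the same contact argument, with the barriers $\pm C_2u^{1/2}$ and $C_2$ large, gives $|W_1|,|W_2|\le C_2u^{1/2}$. By \eqref{model}, $|\partial_\pm Z|\le Cu^{-1/2}$. Since $u$ is comparable to the distance from the curve $u=0$, the function $Z$ is H\"older continuous on $\overline\cT$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:refl}
There is a $C^2$ arc $\Gamma_2$ from a point $P_2\ne O$ of the wall to $P_1$ with the following properties. In the region $\Omega_2$ bounded by $\Gamma_2$, $S$ and the wall, \eqref{ss} has a solution $\varphi<0$ that satisfies the slip condition. It is smooth up to the boundary away from $\Gamma_2$, and $C^1$ with $c>0$ on $\overline{\Omega_2}$. It is joined to state (1) by a shock along $S$, on which \eqref{jump} holds. On $\Gamma_2$ we have $\varphi=0$ and $q=c\,\tau(\sigma)$, the tangent is $\tau(\sigma+\pi/2)$, and
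\begin{equation}\label{curv}
-\frac{d\sigma}{d\ell}=\rho+\frac{mN}{r},\qquad N\ge0,
\end{equation}
where $\ell$ is arc length. At $P_2$ we have $\sigma=0$. At $P_1$ we have $\sigma=\gamma-\pi/2$, $N=0$ and $\rho=\rho_1$.
\end{proposition}

\begin{proof}
By \eqref{alg}, $\rho=\cot\mu/u=(N+\sin(\theta-\sigma)/\sin\mu)/r$. By Lemma \ref{lem:bound} and \eqref{novac}, this is continuous and positive on $\overline\cT$. Thus $q=c\,\tau(\sigma)/\sin\mu$ is continuous there too.

Along a level curve of $u$ we have $d\xi=2f\sin\mu\,\tau(\sigma+\pi/2)\,dt$. Hence $dY/dt\ge2f_0\sin^2\gamma$. It follows that $(u,Y)$ maps $\overline\cT$ homeomorphically onto the triangle $\{u\ge0,\ 0\le Y\le(u_0-u)\sin\gamma\}$. In these coordinates
\[
X_Y=-\tan\sigma,\qquad X_u=-\frac{\cos\mu}{\cos\sigma}<0\quad(u>0).
\]
So $(s,t)\mapsto\xi$ is one-to-one on $\overline\cT$, and is a diffeomorphism where $u>0$. The function $\varphi=-u^2/2$ satisfies \eqref{defs}, since $\partial_\pm u=-1$. It therefore solves \eqref{nd}. The slip condition is the relation $\sigma=0$ on $s=t$.

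We have $\kappa\sin2\mu/u=(2\rho+Z)\sin^2\mu$. By \eqref{angles}, the curvature of a level curve is
\[
-\frac{(\partial_+-\partial_-)\sigma}{2\sin\mu}=\frac{A+B+2(2\rho+Z)\sin^2\mu}{4\sin\mu}.
\]
This is continuous on $\overline\cT$, and equals $\rho+Z$ where $u=0$. Hence the graphs $X=X(u,\cdot)$ converge in $C^2$ to an arc $\Gamma_2$ that satisfies \eqref{curv}.

On $S$ we have $u=|\xi-P_1|$, so that $\varphi=\varphi_1$. Let $\nu=\tau(\gamma+\pi/2)$. On both sides of $S$ we have $q=u\tau(\gamma)-c\nu$, that is, $v=P_1-c\nu$. So $\rho q\cdot\nu=-1$ on both sides, and the Rankine--Hugoniot condition holds. Since $O_1=P_1-c_1\nu$ lies on the axis, $N=r(P_1)(\rho-\rho_1)$ behind $S$. As $R^{m/2}N$ is constant on $S$, we obtain \eqref{jump} with $\rho_*=\cot\gamma/u_0$, which exceeds $\rho_1$ because $\gamma<\mu_1$. The values at $P_1$ follow.
\end{proof}

\subsection{The flow near the vertex}
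If $U>c_1$, the vertex lies outside $\mathcal C_1$, and a steady conical flow is attached to it. Let $\vartheta$ be the polar angle from the positive $z$-axis, and let $e,e_\vartheta$ be the polar frame. Put
\[
b=\sqrt{U^2-c_1^2},\qquad \vartheta_M=\arcsin(c_1/U).
\]
By \eqref{cond}, $\theta<\vartheta_M<\pi/2$. The ray $\vartheta=\vartheta_M$ generates the Mach cone. It touches $\mathcal C_1$ at the point $P_3$ with $|P_3|=b$. We look for a solution
\[
\varphi=b|\xi|\cosh\psi(\vartheta)-\tfrac12(|\xi|^2+b^2),\qquad \psi>0,\qquad \psi'=-\tan\chi .
\]
Then $v=b\cosh\psi\,e-c\sin\chi\,e_\vartheta$ and $c=b\sinh\psi/\cos\chi$. Equation \eqref{nd} becomes
\begin{equation}\label{ode}
\chi'=\coth\psi+\frac{mN}{\cos\chi\sin\vartheta},\qquad N=\coth\psi\cos\chi\sin\vartheta-\sin\chi\cos\vartheta .
\end{equation}
The slip condition is $\chi(\theta)=0$.

\begin{lemma}\label{lem:tip}
If $U>c_1$, there is such a solution on $[\theta,\vartheta_M)$ whose potential and velocity tend to those of state (1) as $\vartheta\to\vartheta_M$. It is supersonic in $\Omega_3=\{\theta<\vartheta<\vartheta_M,\ |\xi|<be^{-\psi}\}$. The arc $\Gamma_3=\{|\xi|=be^{-\psi}\}$ runs from $P_3$ to a point $P_4$ of the wall. It is $C^2$, and on it $\varphi=0$, $q=c\,\tau(\sigma)$ is normal, and \eqref{curv} holds. The angle $\sigma$ decreases from $\theta-\vartheta_M-\pi/2$ to $-\pi$.
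\end{lemma}

\begin{proof}
Solve \eqref{ode} with $\psi(\theta)=\psi_0>0$ and $\chi(\theta)=0$. Differentiation gives
\[
N'=(\coth\psi-\chi')(\coth\psi\sin\chi\sin\vartheta+\cos\chi\cos\vartheta)=-mN(\coth\psi\tan\chi+\cot\vartheta).
\]
Hence $N$ is a positive multiple of $(\sinh\psi/\sin\vartheta)^m$. As long as $\psi>0$ and $\vartheta\le\vartheta_M$, it follows that
\[
\chi'>\coth\psi>1/\psi,\qquad 0\le\tan\chi<\coth\psi\tan\vartheta_M .
\]
So $\psi$ decreases, and the solution continues until $\psi$ vanishes. If $\psi(\vartheta_1)\le h$ and $\vartheta_1+\pi h/2<\vartheta_M$, then $\psi$ must vanish before $\vartheta_M$, because $\chi<\pi/2$.

Consequently, the set of $\psi_0$ for which $\psi$ vanishes before $\vartheta_M$ is open and contains all small $\psi_0$. The set for which $\psi>0$ on $[\theta,\vartheta_M]$ is open as well. It contains all large $\psi_0$, since $|\psi'|\le C$ while $\psi\ge1$. Choose $\psi_0$ in neither set. Then $\psi\to0$ as $\vartheta\to\vartheta_M$.

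If $\chi$ had a limit less than $\pi/2$, then $\psi\le C(\vartheta_M-\vartheta)$, and $\chi'>1/\psi$ would not be integrable. So $\chi\to\pi/2$. From $\rho b\cosh\psi\sin\vartheta=N+\sin\chi\cos\vartheta$ and $N\to0$ we get $c\to b\tan\vartheta_M=c_1$. Thus $v\to be-c_1e_\vartheta=Ue_1$.

Finally $\varphi=-\frac12(|\xi|-be^{\psi})(|\xi|-be^{-\psi})$. On $\Gamma_3$ we find $q=c\,(\cos\chi\,e-\sin\chi\,e_\vartheta)$, so that $\sigma=\theta-\vartheta+\chi-\pi$. The curvature is $(\chi'-1)\cos\chi/|\xi|=\rho+mN/r$, which is continuous up to $P_3$.
\end{proof}

\subsection{Simplification of Problem A}
If $U\le c_1$, put $P_3=(U-c_1,0)$, and let $\Omega_3$ and $\Gamma_3$ be empty. In all cases let $\Gamma_1$ be the arc of $\mathcal C_1$ from $P_1$ to $P_3$, carrying state (1). On it $N=0$, and $\sigma$ decreases from $\gamma-\pi/2$ to $\theta-\pi$ if $U\le c_1$, or to $\theta-\vartheta_M-\pi/2$ if $U>c_1$.

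By Proposition \ref{prop:refl} and Lemma \ref{lem:tip}, $\sigma$, $\rho$ and $N$ are continuous along $\Gamma=\Gamma_2\cup\Gamma_1\cup\Gamma_3$, and \eqref{curv} holds throughout. Thus $\Gamma$ is a strictly convex $C^2$ arc that turns by at most $\pi$. It starts orthogonally from the wall, and ends orthogonally on the axis or on the wall. With the wall, and with the axis if $U<c_1$, it bounds a convex plane domain $\Omega$. The arc $\Gamma$ is tangent to $S$ at $P_1$ and, if $U>c_1$, to the Mach ray at $P_3$. Hence $\Omega$, $\Omega_2$, $\Omega_3$ are disjoint and fill the convex hull of $\Omega\cup\{O,P_0\}$. This hull lies in $\{z\le c_0\}$.

From now on $\nu$ denotes the outer unit normal of the domain under discussion. On $\Gamma$ we have $\nu=-\tau(\sigma)$ and $q=-c\nu$. The meridional and azimuthal curvatures of the surface of revolution are
\[
k_1=\rho+\frac{mN}{r},\qquad k_2=\frac{\nu_r}{r}=\rho-\frac Nr .
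\]
Its mean curvature is therefore
\begin{equation}\label{H}
H:=\frac{k_1+mk_2}{n-1}=\rho|_\Gamma>0 .
\end{equation}
Note that $k_2<0$ at $P_4$, so the surface itself need not be convex.

\begin{center}
\fbox{\parbox{0.9\linewidth}{\textbf{Problem B.} Find a solution $\varphi>0$ of \eqref{ss} in $\Omega$ with $\partial_\nu\varphi=0$ on the wall, and with $\varphi=0$ and $D\varphi=-\nu/H$ on $\Gamma\setminus\{O\}$.}}
\end{center}

By \eqref{H}, the last condition says that the flow is continuous across $\Gamma$. We shall see that it follows from the others.

\begin{theorem}\label{thmB}
Problem B has an axisymmetric solution
\[
\varphi\in\mathrm{Lip}(\overline\Omega)\cap C^1(\overline\Omega\setminus\{O\})\cap C^\infty(\overline\Omega\setminus(\Gamma\cup\{O\})).
\]
It satisfies $\varphi\ge\frac12\dist(\cdot,\Gamma)^2$ and $\rho\in L^1(\Omega)$.
\end{theorem}

\section{Analysis of the flow inside the sonic surface}\label{sec3}

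Put $w=\sqrt{2\varphi}$ and $W=\sqrt{1+|Dw|^2}$, so that $c=wW$. Equation \eqref{ss} becomes
\begin{equation}\label{min}
\dv\frac{Dw}{W}+\frac{n}{wW}=0\quad\text{in the domain }\Omega\subset\R^n,
\end{equation}
which is the equation of minimal graphs in hyperbolic space \cite{Lin}. In the half-plane it reads
\[
\cN w:=\Big(\delta_{ij}-\frac{w_iw_j}{W^2}\Big)w_{ij}+\frac{m}{r}\partial_rw+\frac nw=0 .
\]
For any smooth $w>0$, the left-hand side of \eqref{nd} equals $w\,\cN w$.

We first remove the vertex and the axis. If $U>c_1$, let $\Omega_\delta=\Omega$. If $U\le c_1$, take the radius of $\mathcal C_1$ that ends at the point of $\Gamma_1$ with $r=\delta$. Cut from $\Omega$ the thin part between this radius and the axis. Then round off the new corner on the wall, in a small neighbourhood, keeping convexity.

In both cases $\Omega_\delta$ is a convex plane domain with closure in $\{r>0\}$. Its boundary consists of a closed arc $\Gamma_\delta\subset\Gamma$ and a smooth open arc $\Sigma_\delta$. The latter is straight near its ends, where it meets $\Gamma_\delta$ at right angles. Following \cite{S09,HLY}, we consider for $\varepsilon>0$ the problem
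\begin{equation}\label{reg}
\cN w=0\ \text{ in }\Omega_\delta,\qquad w=\varepsilon\ \text{ on }\Gamma_\delta,\qquad \partial_\nu w=0\ \text{ on }\Sigma_\delta .
\end{equation}

\subsection{Lipschitz estimate}
Let $d_\delta=\dist(\cdot,\Gamma_\delta)$, and put $L=\operatorname{diam}\Omega+2/\min_\Gamma H$. The barriers below come from the paraboloids $(\ell^2-|\xi-V|^2)/2$, which represent constant states.

\begin{lemma}\label{lem:lip}
Let $w\in C^1(\overline{\Omega_\delta})\cap C^\infty(\Omega_\delta\cup\Sigma_\delta)$ be a positive solution of \eqref{reg}, and let $\varphi=w^2/2$. Then, for every point $V$ of the plane domain $\Omega_\delta$,
\begin{equation}\label{barriers}
\max\{\varepsilon^2,\ d_\delta(V)^2-|\xi-V|^2\}\le2\varphi\le\varepsilon^2+2Ld_\delta-d_\delta^2 .
\end{equation}
Moreover $|D\varphi|\le L$.
\end{lemma}

\begin{proof}
Let $\tilde w>0$ be smooth near $\xi_0\in\overline{\Omega_\delta}\setminus\Gamma_\delta$, and let $w-\tilde w$ have a positive local maximum at $\xi_0$. If $\xi_0\in\Sigma_\delta$, assume that $\partial_\nu\tilde w(\xi_0)\ge0$. Then $D(w-\tilde w)=0$ at $\xi_0$. Indeed, on $\Sigma_\delta$ the normal derivative is nonnegative because of the maximum, and nonpositive by assumption. Hence $D^2(w-\tilde w)\le0$ at $\xi_0$, and $\cN\tilde w(\xi_0)>0$. In the same way, a negative local minimum, with $\partial_\nu\tilde w\le0$ on $\Sigma_\delta$, forces $\cN\tilde w(\xi_0)<0$.

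1. The constant $\varepsilon$ satisfies $\cN\varepsilon>0$, so $w\ge\varepsilon$. Next let $\tilde w^2=d_\delta(V)^2-|\xi-V|^2$, on the disc where this is positive. The disc does not meet $\Gamma_\delta$. By \eqref{nd}, $\tilde w\,\cN\tilde w=m\,r(V)/r>0$. By convexity, $\tilde w\,\partial_\nu\tilde w=(V-\xi)\cdot\nu\le0$ on $\Sigma_\delta$. This proves the lower bound.

2. Suppose that $w-(\varepsilon^2+2Ld_\delta-d_\delta^2)^{1/2}$ has a positive maximum at $\xi_0$. Then $d:=d_\delta(\xi_0)>0$. Let $Q\in\Gamma_\delta$ be a nearest point. We have $\xi_0=Q-d\nu(Q)$ and $d\,k_1(Q)\le1$. This remains true if $Q$ is an end point, because $\Omega_\delta$ is convex and has a right angle there.

Take $0<k<k_1(Q)$, and put $V=Q-\nu(Q)/k$ and $\tilde d=1/k-|\xi-V|$. Near $Q$, the arc $\Gamma_\delta$ lies in the disc $\{\tilde d\ge0\}$. For $\xi\in\overline{\Omega_\delta}$ near $\xi_0$, the ray from $V$ through $\xi$ meets $\Gamma_\delta$ near $Q$. Hence $d_\delta\le\tilde d$ near $\xi_0$, with equality at $\xi_0$.

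Let $\tilde w^2=\varepsilon^2+2L\tilde d-\tilde d^2$. Then $w-\tilde w$ has a positive local maximum at $\xi_0$. There $D\tilde w$ is a positive multiple of $\xi_0-Q$. So, by convexity, $\partial_\nu\tilde w(\xi_0)\ge0$ if $\xi_0\in\Sigma_\delta$. Since $|D\tilde d|=1$, a direct computation at $\xi_0$ gives
\[
\begin{aligned}
\tilde w\,\cN\tilde w&=n-1-(L-d)\Big(\frac{k}{1-dk}+\frac{mk_2(Q)}{1-dk_2(Q)}\Big)\\
&\le n-1-(L-d)\big(k+mk_2(Q)\big).
\end{aligned}
\]
Here $1-dk_2(Q)=r(\xi_0)/r(Q)>0$. By \eqref{H} and the choice of $L$, the right-hand side is negative for $k$ close to $k_1(Q)$. This contradiction proves \eqref{barriers}. In particular $c^2\le L^2+\varepsilon^2$ on $\Gamma_\delta$.

3. In this step we work in $\R^n$, where the equation is $a^{ij}\Psi_{ij}=0$. The function $F=c^2/2$ satisfies $DF=D^2\Psi\,q$. Differentiating the equation along $q$, we find
\[
a^{ij}F_{ij}-\frac{2}{c^2}(DF-q)\cdot DF+\frac{2}{c^4}(q\cdot DF)^2=a^{ij}\Psi_{il}\Psi_{lj}\ge0 .
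\]
On $\Sigma_\delta$ the vector $q$ is tangent to the meridian, whose curvature $k_\Sigma$ is nonnegative. Differentiating $\partial_\nu\varphi=0$ along it gives $\partial_\nu F=-k_\Sigma|q|^2\le0$. By the strong maximum principle and Hopf's lemma, $F$ attains its maximum on $\Gamma_\delta$. Therefore $|D\varphi|^2=c^2-w^2\le L^2$.
\end{proof}

\subsection{The continuity method}

\begin{lemma}\label{lem:exist}
For every $\varepsilon>0$, problem \eqref{reg} has a solution as in Lemma \ref{lem:lip}.
\end{lemma}

\begin{proof}
We use $s=1/\varepsilon$ as the parameter. Write $w=\varepsilon+f$. The equation becomes
\[
\mathcal F(s,f):=\Big(\delta_{ij}-\frac{f_if_j}{1+|Df|^2}\Big)f_{ij}+\frac mr\partial_rf+\frac{ns}{1+sf}=0 .
\]
Fix $p>2$. Let $\mathcal X$ be the space of $f\in W^{2,p}(\Omega_\delta)$ with $f=0$ on $\Gamma_\delta$ and $\partial_\nu f=0$ on $\Sigma_\delta$. Let $J$ be the set of $s\ge0$ for which $\mathcal F(s,f)=0$ has a solution $f\in\mathcal X$ with $f\ge0$. Such a solution is in $C^1(\overline{\Omega_\delta})$ and is smooth in $\Omega_\delta\cup\Sigma_\delta$. Clearly $0\in J$.

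Near each of the two corners we reflect evenly across $\Sigma_\delta$. The corner then becomes a point of a $C^2$ Dirichlet boundary. The principal coefficients stay continuous, because $\partial_\nu f=0$ on $\Sigma_\delta$. So the standard interior and boundary estimates \cite{GT,LU} apply on all of $\overline{\Omega_\delta}$.

\textit{Step} 1. $J$ is open. The linearization of $\mathcal F$ at a solution has continuous principal coefficients, first-order coefficients in $L^p$, and the zero-order coefficient $-ns^2/(1+sf)^2\le0$. Its principal part is an isomorphism $\mathcal X\to L^p$. This follows by linear deformation to the Laplacian, using the $W^{2,p}$ estimate and the maximum principle. The other terms are compact. An element of the kernel is smooth in $\Omega_\delta\cup\Sigma_\delta$, so it vanishes by the maximum principle and Hopf's lemma. The implicit function theorem gives solutions for nearby $s\ge0$. They are nonnegative by Lemma \ref{lem:lip}.

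\textit{Step} 2. $J$ is closed. Lemma \ref{lem:lip} gives $0\le f\le Lsd_\delta$ and $|Df|\le Ls$. For bounded $s$, the plane divergence of $Df/\sqrt{1+|Df|^2}$ is therefore bounded, and the equation is uniformly elliptic. The H\"older estimates for the gradient at Dirichlet and conormal boundaries \cite{LU} bound $Df$ in a H\"older space. The linear theory then bounds $f$ in $W^{2,p}$, and we can pass to the limit in $s$.

Thus $J=[0,\infty)$.
\end{proof}

Now let $\varepsilon=\delta\to0$, and write $d=\dist(\cdot,\Gamma)$. By Lemma \ref{lem:lip}, a subsequence converges to an axisymmetric function $\varphi$ with
\begin{equation}\label{limit}
|D\varphi|\le L,\qquad \tfrac12\big(d(V)^2-|\xi-V|^2\big)\le\varphi(\xi)\le Ld(\xi)
\end{equation}
for all $\xi,V$ in the closed plane domain $\overline\Omega$. In particular $\varphi\ge d^2/2$. The convergence is smooth away from $\Gamma$ and the axis. The approximate densities are at most $1/d$. By dominated convergence, the integral identity of Problem A holds over $\Omega$ for all $\zeta\in C_c^\infty(\R^n\setminus\Gamma)$. By elliptic regularity, $\varphi$ is smooth in $\overline\Omega\setminus(\Gamma\cup\{O\})$, axis included.

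The approximate solutions satisfy $|\rho D\varphi|<1$. Integrating \eqref{ss} gives $n\int\rho\le|\Gamma|$ for each of them. Hence $\rho\in L^1(\Omega)$ by Fatou's lemma.

\subsection{Continuity across the sonic surface}
We use the following form of De Giorgi's regularity theorem \cite[Chapter 26]{Ma}, in which $\operatorname{Per}$ denotes the perimeter.

\begin{quote}
(R) Let $E_i$ be sets of finite perimeter in an open set $\mathcal O$. Suppose that $\operatorname{Per}(E_i;\mathcal O)\le \operatorname{Per}(E';\mathcal O)+C|E_i\triangle E'|$ whenever $E_i\triangle E'\Subset\mathcal O$, with $C$ independent of $i$. If $E_i$ converges in $L^1_{loc}$ to a half-space, then the normals of $\partial E_i$ converge to that of the half-space, uniformly on compact subsets of $\mathcal O$.
\end{quote}

\begin{lemma}\label{lem:sonic}
If $Q\in\Gamma\setminus\{O\}$, then $D\varphi(\xi)\to-\nu(Q)/H(Q)$ as $\xi\to Q$ in $\Omega$.
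\end{lemma}

\begin{proof}
Constants may depend on $Q$ and on the compact sets considered. In \eqref{limit}, choose $V$ on the inner normal of $\Gamma$ through $\xi$, at a small fixed distance from $\Gamma$. This gives
\begin{equation}\label{nondeg}
d\le Cw^2\quad\text{near }Q .
\end{equation}

1. If $Q$ is not on the wall, let $G=\Omega\subset\R^l$ with $l=n$, and let $\bm j=0$. If $Q$ is on the wall, let $l=2$, and let $G$ be the plane domain $\Omega$ together with its mirror image in the wall. In this case we extend $w$, and the vector field $\bm j=(0,m/r)$, by reflection. In both cases, near $Q$, the boundary $\partial G$ is $C^2$, the field $\bm j$ is bounded, $w\in C^2(G)$, and
\begin{equation}\label{weighted}
-\dv\frac{Dw}{W}=\frac n{wW}+\frac{\bm j\cdot Dw}{W}.
\end{equation}
The function $\bm j\cdot\nu(Q)$ has a limit $j_0$ at $Q$, equal to $0$ or to $mk_2(Q)$. If $\Pi$ is the second fundamental form of $\partial G$ at $Q$, then
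\begin{equation}\label{trace}
\operatorname{tr}\Pi+j_0=(n-1)H(Q).
\end{equation}

Let $\xi^i\to Q$ and $h_i=w(\xi^i)\to0$. Take coordinates $(x',x_l)$ centred at the point of $\partial G$ nearest to $\xi^i$, with $x_l$ along the inner normal and with convergent frames. Let
\[
E=\{(\xi,y):\xi\in G,\ 0<y<w(\xi)\},\qquad E_i=h_i^{-1}E .
\]
By \eqref{nondeg}, on compact subsets of $\{y>0\}$ the sets $E_i$ converge to $\{x_l>0\}$, and
\begin{equation}\label{slab}
\big|x_l/h_i-\tfrac12\Pi(x',x')\big|\le Cy^2+o(1)\quad\text{on }\partial E_i .
\end{equation}
The constant in \eqref{slab} is that of \eqref{nondeg}, so it does not depend on the compact set.

2. We check the hypothesis of (R) on an open set $\mathcal O\Subset\{y>0\}$. On $h_i\mathcal O$ we have $y\ge h_i/C$. Extend $d$ as the signed distance to $\partial G$, and choose $\delta'>0$ so small that $w<h_i/C$ where $0<d\le\delta'$. Define a unit vector field by
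\[
\bm V=(-Dw,1)/W\ \text{ where }d>\delta',\qquad \bm V=(-Dd,0)\ \text{ where }d<\delta' .
\]
It is the outer normal on $\partial E\cap h_i\mathcal O$. Its component along $Dd$ jumps upward across $\{d=\delta'\}$. By \eqref{weighted}, we have $\dv\bm V\ge-C$ as a measure on $h_i\mathcal O$, and $\dv\bm V\le C/h_i$ in $E\cap h_i\mathcal O$. The divergence theorem gives the perimeter inequality for $E$ with the constant $C/h_i$. After scaling, it holds for $E_i$ with the constant $C$.

By (R), on each compact set and for large $i$, the surface $\partial E_i$ is a graph $x_l=h_ig_i(x',y)$ with $h_iDg_i\to0$ uniformly. By \eqref{slab}, the $g_i$ are locally bounded. Equation \eqref{weighted} prescribes the mean curvature of this graph, and takes the form
\[
\Big(\delta_{ab}-\frac{h_i^2\,\partial_ag_i\,\partial_bg_i}{1+h_i^2|Dg_i|^2}\Big)\partial_{ab}g_i-\frac ny\,\partial_yg_i=-j_0+o(1),
\]
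where $a,b$ run over $(x',y)$. By interior $W^{2,p}$ estimates, a subsequence converges in $C^1_{loc}$ to a solution $g$ of $\Delta g-ng_y/y=-j_0$ on $\{y>0\}$.

3. Put $\hat g=g-\frac12\Pi(x',x')-\frac12H(Q)y^2$. By \eqref{trace} and \eqref{slab},
\[
\Delta\hat g-\frac ny\hat g_y=0,\qquad |\hat g|\le Cy^2 .
\]
The positive function $\mathcal B=1+y^{n+1}+|x'|^2+\frac{l-1}{n-1}y^2$ solves the same equation. Moreover $\hat g/\mathcal B\to0$ uniformly as $y\to0$ and as $|x'|+y\to\infty$. The maximum principle gives $|\hat g|\le\epsilon\mathcal B$ for every $\epsilon>0$. Hence $\hat g=0$.

It follows that $Dg_i(0,1)\to(0,H(Q))$. Differentiating the identity
\[
w\big(h_ix',\,h_i^2g_i(x',y)\big)=h_iy
\]
at $(x',y)=(0,1)$, we obtain
\[
D\varphi(\xi^i)=\frac{(-h_iD_{x'}g_i,\,1)}{\partial_yg_i}(0,1)\longrightarrow\frac{(0,1)}{H(Q)} .
\]
This is the assertion.
\end{proof}

This completes the proof of Theorem \ref{thmB}.

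\subsection{The proof of the main theorem}
The necessity of \eqref{cond} is Lemma \ref{lem:local}. Assume \eqref{cond}. Define $\varphi$ in $\Omega_2$, $\Omega_3$ and $\Omega$ by Proposition \ref{prop:refl}, Lemma \ref{lem:tip} and Theorem \ref{thmB}. In the rest of $\Lambda$, put $\varphi=\varphi_0$ for $z>c_0$ and $\varphi=\varphi_1$ for $z<c_0$.

The function $\varphi$ is locally Lipschitz. It is $C^1$ across $\Gamma\setminus\{O\}$ by \eqref{H} and Lemma \ref{lem:sonic}, and across the Mach cone by Lemma \ref{lem:tip}. This gives (i), (ii) and (iii).

The bounds for $v$ and $1/\rho$ follow from Section \ref{sec2} and \eqref{limit}. The density is continuous on $\overline\Omega\setminus\{O\}$, and it is bounded in $\Omega_2$ and $\Omega_3$. If $U>c_1$, then $O\notin\overline\Omega$. If $U<c_1$, then $\rho\le1/d$ is bounded near $O$. This proves (iv).

On both sides of each shock, with the normal $\nu$ pointing upstream, we have $v\cdot\nu+c=\xi\cdot\nu$. Hence $\rho q\cdot\nu=-1$ and $[v]=-[c]\nu$, where brackets denote jumps. Since $p=-c$ and the internal energy is $c^2/2$, it follows that
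\begin{gather*}
[\rho q\cdot\nu]=0,\qquad [\rho(q\cdot\nu)v+p\nu]=0,\\
\big[\tfrac12\rho(q\cdot\nu)(|v|^2+c^2)+pv\cdot\nu\big]=-\tfrac12\big[(v\cdot\nu+c)^2\big]=0 .
\end{gather*}
Thus mass, momentum and energy are conserved across the shocks. They are conserved in the regions of smooth potential flow, and across the surfaces where the flow is continuous. The slip condition holds on the wall. The remaining points form a set of codimension at least two. There $\rho$ is integrable and the fluxes are bounded, because $|\rho q|<1$ in $\Omega$. A cut-off argument removes this set. Hence $\varphi$ solves Problem A and satisfies (v). It is a regular reflection by Proposition \ref{prop:refl}. \qed

\section{Further discussions}\label{sec4}

\subsection{Comparison with the wedge}
For a wedge one has $m=0$. The source terms in \eqref{eqA} then vanish, so that $A=B=0$, and $\Omega_2$ carries the constant state of density $\rho_*$ found in \cite{S09}. For a cone, \eqref{eqA} gives $A,B>0$ in the interior of $\Omega_2$. Both families of characteristics are curved there, and the flow is nowhere uniform. By \eqref{jump}, the reflected shock has the strength of the wedge solution at $P_0$, and dies out at $P_1$. As the left-hand side of \eqref{cond} increases to $1$, the angle $\gamma$ tends to zero and $\rho_*=\cot\gamma/u_0$ tends to infinity. The threshold therefore marks the concentration of mass on the wall.

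\subsection{Questions left open}
We have not proved uniqueness. The nonexistence statement concerns regular reflections only, and says nothing about general weak solutions or solutions with concentrated mass. In the sonic case $U=c_1$ we have shown that the density is integrable at the vertex, but not how it behaves there. For an inclined or non-circular cone, the supersonic problem has three independent variables when $n=3$, and the method of Section \ref{sec2} does not apply.

\appendix
\section{Characteristic identities}\label{app}

\subsection*{Proof of \eqref{angles}}
Write $\tau_+=\tau(\alpha)$ and $\tau_-=\tau(-\beta)$. By \eqref{defs}, $q=u\tau_+-c\,\tau'(\alpha)$. Apply $\partial_-$ and take the scalar product with $\tau_+$. Since $\partial_-q=D^2\Psi\,\tau_--\tau_-$ and $\partial_-u=-1$, we get
\[
c\,\partial_-\alpha=2\sin^2\mu+D^2\Psi[\tau_+,\tau_-].
\]
In the frame $\tau(\sigma),\tau'(\sigma)$, the matrix $(a^{ij})$ is $\operatorname{diag}(-\cot^2\mu,1)$. So $D^2\Psi[\tau_+,\tau_-]=-\sin^2\mu\;a^{ij}\Psi_{ij}$, and
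\[
u\,\partial_-\alpha=\big(1-\tfrac12a^{ij}\Psi_{ij}\big)\sin2\mu .
\]
The same formula holds for $u\,\partial_+\beta$. Hence each equation in \eqref{angles} is equivalent to \eqref{nd}.

\subsection*{Proof of \eqref{eqN}}
From here on we use only \eqref{alg} and \eqref{sys}. The formula $u\partial_\pm R=p_\pm$ is immediate. Regard $N$ as the function of $(\alpha,\beta,R)$ given by \eqref{alg}. Then
\[
\frac{\partial N}{\partial\alpha}=-\frac{p_-}{2\sin^2\mu},\qquad
\frac{\partial N}{\partial\beta}=-\frac{p_+}{2\sin^2\mu},\qquad
\frac{\partial N}{\partial R}=\cot\mu .
\]
Using \eqref{angles} and $(\kappa-1)\cot\mu=mN/(2R)$, we find
\[
\partial_+N=\frac{p_-A}{2\sin^2\mu}+(1-\kappa)\cot\mu\,\frac{p_+}{u}=\frac{p_-A}{2\sin^2\mu}-\frac m2\frac{N}{R}\,\partial_+R .
\]
This is the first identity in \eqref{eqN}. The second is obtained in the same way.

\subsection*{Proof of \eqref{eqA}}
Put $\eta=N/R$ and
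\[
K=\kappa\sin2\mu=\sin2\mu+m\eta\sin^2\mu,\qquad \tilde K=2\kappa\cos^2\mu .
\]
At fixed $\eta$, the derivative of $K$ with respect to $2\mu$ is $\tilde K-1$. Also $\partial_+(2\mu)=K/u-A$. The equations for $f$ and $g$ give
\[
\partial_-\partial_+-\partial_+\partial_-=\frac{\tilde K}{u}(\partial_+-\partial_-).
\]
Applying this to $\alpha$, we obtain
\[
-u\partial_-A=\partial_+K+\frac Ku-\tilde K\Big(A+\frac Ku\Big)=(1-2\tilde K)A+m\sin^2\mu\;\partial_+\eta .
\]
By \eqref{eqN},
\[
\partial_+\eta=\frac{p_-A}{2R\sin^2\mu}-\frac{\lambda p_+N}{Rr}.
\]
Substitution gives the first identity in \eqref{eqA}. The second follows by applying the commutator to $\beta$.

\end{document}
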